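\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\bar{\mathbb{E}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eop}{\hfill $\Box$}

\begin{document}

\begin{center}
{\Large\bf A canonical integration theory along multidimensional fractional Brownian motion with arbitrary Hurst index by local renormalization}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
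\end{center}

\begin{quote}
\footnotesize
When the Hurst index $\alpha$ is at most $1/4$, the iterated integrals of the polygonal approximations of multidimensional fractional Brownian motion diverge. The rough paths constructed in this range depend on arbitrary choices, and none of them can be local. We prove that there is nevertheless a canonical local integration theory for every $\alpha\in(0,1/2)$.

Consider the parallel transport along the approximations for an arbitrary smooth bounded connection. After finitely many counterterms, polynomial in the curvature and its covariant derivatives, have been added to the equation, the conditional expectations of the solution given finitely many values of the path converge in every $L^p$. The limit does not depend on the interpolation, and it is the usual one for $\alpha>1/4$. This covers linear differential equations, line integrals and their iterates.

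The limiting iterated integrals are generalized Wiener functionals. The local stationary multiplicative functionals of this kind form a finite-dimensional family. If $1/\alpha$ is not an even integer, exactly one of them is self-similar and symmetric. The main tool is a sewing argument in a norm built from a Markov representation of fractional Brownian motion.
\end{quote}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The $d$-dimensional fractional Brownian motion (fBm) with Hurst index $\alpha$ is the centered Gaussian process $B_t=(B_t(1),\ldots,B_t(d))$, $t\in\R$, with independent components, $B_0=0$ and
\begin{equation}
\E|B_t(i)-B_s(i)|^2=|t-s|^{2\alpha}.
\end{equation}
Its increments $\del B_{st}=B_t-B_s$ are stationary, its law is invariant under the rescalings $B_t\to c^{-\alpha}B_{ct}$, and its paths are $\beta$-H\"older for every $\beta<\alpha$. Throughout, $0<\alpha<1/2$ and $N=\lfloor 1/\alpha\rfloor$.

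In Lyons' theory \cite{Lyo}, integration along $B$ rests on a {\em rough path}. This is a family of substitutes $Z^n_{st}\in T_n:=(\R^d)^{\otimes n}$ for the iterated integrals of $B$, which is
\begin{itemize}
\item[(i)] {\em H\"older continuous}: $|Z^n_{st}|\lesssim|t-s|^{n\beta}$ for $\beta<\alpha$;
\item[(ii)] {\em multiplicative}: $Z_{st}=Z_{su}Z_{ut}$ in the tensor algebra;
\item[(iii)] {\em geometric}: the shuffle relations hold.
\end{itemize}
Coutin and Qian \cite{CQ} proved that the iterated integrals of the dyadic polygonal approximations of $B$ converge to a rough path if $\alpha>1/4$, and that the L\'evy area diverges if $\alpha\le1/4$. Rough paths exist for all $\alpha$ by an abstract theorem \cite{LV}. Unterberger \cite{Unt} constructed explicit ones by Fourier normal ordering, and further constructions followed \cite{NT,Unt2,Xu}.

Each of these constructions involves a choice, and the solutions of differential equations depend on it. In \cite[subsection 2.5]{Unt} this is contrasted with quantum field theory. There the counterterms are local, two schemes differ by finitely many parameters, and the resummed series defines a single theory. Unterberger asks whether anything singles out a scheme for fBm.

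The answers known so far are negative. For $\alpha\le1/4$ and $d\ge2$, Chevyrev and Ferrucci \cite{CF} showed that no square-integrable rough path over $B$ is {\em local}, in the sense that $Z_{st}$ depends only on the increments of $B$ in $[s,t]$. Han \cite{Han} removed the integrability assumption. Xu \cite{Xu} showed that stationarity, causality and self-similarity do not force uniqueness. Hairer's variance renormalization \cite{Hai} has a canonical limit, but $B$ itself disappears from it.

We show that the field-theoretic picture does hold, for every $\alpha$, once convergence in probability is replaced by convergence of conditional expectations.

\bigskip

The L\'evy area explains why this is the right notion. Let $a^\eta_{st}$ be the area of the polygon with mesh $\eta$, and let $\alpha<1/4$. Its variance is of order $(t-s)\eta^{4\alpha-1}$. The divergence comes from oscillations at scale $\eta$, which an observer who knows finitely many values of $B$ does not see. For this observer the expectation of $a^\eta_{st}$ converges. The expectation of $(a_{st}^\eta)^2$ diverges, but only by a deterministic multiple of $t-s$. Such a term can be removed by adding a constant drift to the equation satisfied by the iterated integrals.

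The difficulty is to pass from single iterated integrals to solutions of equations. The counterterms then exponentiate, and one has to extract a finite limit from a quantity of size $\exp(\pm c\,\eta^{4\alpha-1})$. Pathwise estimates cannot do this. We use instead a norm which ignores the unobserved oscillations and is still submultiplicative under concatenation of time intervals.

\bigskip

Let us fix the setting. The mesh $\eta\le 1$ is a power of $2$. A {\em profile} is a continuous, piecewise $C^1$ map $\varphi:[0,1]\to M_d(\R)$ with $\varphi(0)=0$ and $\varphi(1)=\Id$. It defines the approximations
\begin{equation}
B^\eta_{(j+u)\eta}=B_{j\eta}+\varphi(u)\,\del B_{j\eta,(j+1)\eta},\qquad j\in\Z,\ u\in[0,1].
\end{equation}
The profile $\varphi(u)=u\,\Id$ gives the polygons of \cite{CQ}. Other profiles give, for example, staircases or loops.

A {\em connection} is a family $\A=(\A_1,\ldots,\A_d)$ of smooth functions from $\R^d$ to complex square matrices, bounded together with all their derivatives. Put $\nabla_i=\partial_i+\A_i$. For a tensor $P$, let $P(\nabla)$ be the operator obtained by substituting $\nabla_i$ for the basis vector $e_i$.

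Let $\dd_i$ be the derivation of the tensor algebra with $\dd_ie_j=\del_{ij}$. We call $P$ {\em proper} if $\dd_iP=0$ for all $i$. In that case $P(\nabla)$ is the multiplication by a matrix function $P[\A]$ (Lemma \ref{leibniz}). By the Poincar\'e--Birkhoff--Witt theorem the proper tensors are the polynomials in iterated commutators. So $P[\A]$ is a polynomial in the curvature $F_{ij}=[\nabla_i,\nabla_j]$ and its covariant derivatives.

Given a proper tensor $C^\eta$ and $s,t\in\eta\Z$, the {\em renormalized parallel transport} is the solution of the ordinary differential equation
\begin{equation}\label{eqY}
Y^\eta_{st}(x)=\Id+\int_s^tY^\eta_{su}(x)\Big(\sum_i\A_i(x_u)\,dB^\eta_u(i)+C^\eta[\A](x_u)\,du\Big),\qquad x_u=x+B^\eta_u-B_s .
\end{equation}
Constant connections give all linear equations driven by $B$. Triangular connections give the line integrals of one-forms and their iterates. For a finite set $\pi$ of dyadic times, put
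\[
\F^\pi_{st}=\sigma\big(B_u-B_s;\ u\in\pi\ \text{ or }\ u\notin(s,t)\big).
\]

Our main result is the following.

\begin{Theorem}\label{main}
Let $\alpha\in(0,1/2)$. For every profile there is a proper counterterm $C^\eta=\sum_nC^\eta_n$, where $C_n^\eta\in T_n$ and $n$ runs over the even integers in $[2,N]$, with
\begin{equation}\label{ct}
C^\eta_n=\eta^{n\alpha-1}P_n\quad(n\alpha<1),\qquad |C^\eta_n|\lesssim1+|\log\eta|\quad(n\alpha=1),
\end{equation}
such that the following holds for every connection $\A$, all dyadic $s<t$, every finite set $\pi$ of dyadic times and every $p<\infty$.
\begin{itemize}
\item {\em (convergence)} There are random matrices $Y^\pi_{st}(x)$ such that, for small $\eta$,
\[
\sup_x\big\|\E[Y^\eta_{st}(x)\,|\,\F^\pi_{st}]-Y^\pi_{st}(x)\big\|_{L^p}\lesssim\eta^{\eps_0},
\]
where $\eps_0>0$ depends only on $\alpha$.
\item {\em (universality)} The limit does not depend on the profile.
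\item {\em (gauge covariance)} Let $g$ and $g^{-1}$ be smooth matrix functions, bounded with all their derivatives. The limit for the connection $g^{-1}\A_ig+g^{-1}\partial_ig$ is $g(x)^{-1}Y^\pi_{st}(x)\,g(x+\del B_{st})$.
\item {\em (consistency)} If $\alpha>1/4$, then $Y^\pi_{st}(x)$ is the conditional expectation of the parallel transport along the rough path of Coutin and Qian.
\end{itemize}
\end{Theorem}

For polygons and $1/6<\alpha<1/4$, the whole counterterm is $-c\,\eta^{4\alpha-1}\sum_{i<j}F_{ij}^2$ with $c>0$ (subsection 4.2). Gauge covariance contains the classical chain rule.

The limit is characterized by a Taylor expansion, see (\ref{davie}), in terms of the limits of the renormalized iterated integrals $S^{n,\eta}_{st}\in T_n$. These are defined by
\begin{equation}\label{eqS}
S^\eta_{st}=\sum_{n\ge0}S^{n,\eta}_{st}=1+\int_s^tS^\eta_{su}\Big(\sum_ie_i\,dB^\eta_u(i)+C^\eta\,du\Big).
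\end{equation}
Their limits belong to a space $\G_{st}$ of chaos expansions in the increments of $B$ on $[s,t]$, whose kernels need not have finite variance. A stationary family in these spaces satisfying (i) and (ii) will be called a {\em local multiplicative functional} (Definition \ref{lmf}). Our second result says that these are unique up to finitely many parameters.

\begin{Theorem}\label{uniq}
\begin{enumerate}
\item With the counterterms of Theorem \ref{main}, every $S^{n,\eta}_{st}$ converges in $\G_{st}$. The limit $S$ is a local multiplicative functional which does not depend on the profile.
\item The map $Z\mapsto(\E Z^n_{01})_{2\le n\le N}$ is a bijection from the set of all local multiplicative functionals onto $T_2\times\cdots\times T_N$. Each $Z$ is a limit of solutions of {\rm(\ref{eqS})} for suitable constant tensors $C^\eta$.
\item If $1/\alpha$ is not an even integer, $S$ is the only local multiplicative functional which is self-similar and symmetric.
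\end{enumerate}
\end{Theorem}

The scope of these theorems should be stated plainly. For $\alpha\le1/4$ the conditional expectations cannot be removed, since the area of the polygons receives no counterterm and does not converge. The limit is the martingale $(Y^\pi_{st})_\pi$, not a single random variable. Of the shuffle relations (iii) we retain those in which one factor is an increment of $B$. Equations that are nonlinear in the unknown are not covered, for a reason given in subsection 4.2.

\bigskip

The closest earlier results concern one iterated integral at a time. Ursitti \cite{Urs} continued the expected iterated integrals meromorphically in $\alpha$, and Cass and Ferrucci \cite{CaF} computed the chaos expansions for $\alpha>1/4$. Extending integrals by duality with test variables is an idea used in \cite{ChN} for the divergence integral. Our uniqueness argument follows the one of \cite{CF}, in a larger space. For constant connections the problem is akin to the energy renormalization of spin-boson and polaron Hamiltonians \cite{HLV,Lam}, though the methods differ.

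We also borrow three tools: the representation of fBm by Ornstein--Uhlenbeck processes (see \cite{CC} for a version with a common driving noise), the transfer operators of Euclidean field theory, and multiplicative sewing \cite{Dav,FPM}. That conditional expectations improve sewing estimates is the principle of \cite{Le}.

\bigskip

The article is organized as follows. Section 1 introduces the spaces $\G_{st}$ and the transfer norm. In Section 2 we construct the counterterms and prove Theorem \ref{uniq}. Section 3 contains the estimates for the parallel transport. In Section 4 we finish the proof of Theorem \ref{main} and give some consequences.

\bigskip

{\bf Notations.} We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on $\alpha$, $d$, the profile, the connection, the degrees and the exponents involved, but not on $\eta$, nor on the lengths $h,\ell$. In Sections 2--4 the letters $h,\ell$ denote powers of $2$, and sums over $\ell$ run over powers of $2$. Matrices carry the operator norm, and $1$ also denotes the constant function equal to $\Id$. We fix $\beta$, $\eps$ and $\theta$ with
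\begin{equation}\label{exps}
\frac1{N+1}<\beta<\alpha,\qquad \theta=(N+1)\beta>1,\qquad 0<\eps<\min(\theta-1,\,2\beta-\alpha).
\end{equation}
This is possible because $N\ge2$.

\section{The analysis of local functionals}

For $s<v<t$ put $w_{st}(v)=\min(v-s,t-v)^{\alpha-1}$. Colons denote Wick products, for which we refer to \cite{Jan}.

\begin{Definition}[local functionals]
Let $\G_{st}$ be the space of finite formal sums
\[
f=\sum_{m\ge0}\int_{(s,t)^m}f_m(v_1,\ldots,v_m)\cdot{:}\,dB_{v_1}\otimes\cdots\otimes dB_{v_m}{:}
\]
with symmetric kernels $f_m$ taking values in $(\R^d)^{\otimes m}$, such that
\[
\|f\|=\|f\|_{st}:=\sum_m\int|f_m(v)|\prod_{j=1}^mw_{st}(v_j)\,dv<\infty .
\]
The largest $m$ with $f_m\ne0$ is the degree of $f$, and we write $\E f=f_0$. We call $f$ elementary if its kernels are step functions.
\end{Definition}

The elementary functionals are exactly the polynomials in the increments of $B$ on $[s,t]$, and for them $\E f$ is the expectation. They are dense in the Banach space of functionals of degree at most $n$. Extending the kernels by zero to a larger interval does not increase the norm. Tensor-valued functionals are treated componentwise.

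\begin{Lemma}[product]\label{prod}
Let $s<u<t$. The product of elementary functionals extends to an associative product $\G_{su}\times\G_{ut}\to\G_{st}$, and $\|fg\|_{st}\lesssim\|f\|_{su}\|g\|_{ut}$.
\end{Lemma}

{\bf Proof.} By Wick's formula, the kernels of $fg$ are finite linear combinations of symmetrized contractions of the $f_m\otimes g_{m'}$. In a contraction, some variables $a<u$ of $f$ are paired with variables $b>u$ of $g$ and integrated against the covariance density $\alpha(2\alpha-1)(b-a)^{2\alpha-2}$. The modulus of this density is at most
\[
(u-a)^{\alpha-1}(b-u)^{\alpha-1}\le w_{su}(a)\,w_{ut}(b).
\]
For the unpaired variables, use $w_{st}\le w_{su}$ on $(s,u)$ and $w_{st}\le w_{ut}$ on $(u,t)$. This proves the bound. The rest follows by density. \eop

\medskip

The next lemma explains why only constants need to be subtracted.

\begin{Lemma}[centered sums]\label{gain}
Divide $[s,t]$ into $J$ equal intervals $I_1,\ldots,I_J$, and let $f^j\in\G_{I_j}$ with $\E f^j=0$. Then
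\[
\Big\|\sum_jf^j\Big\|_{st}\le\frac2\alpha\,J^\alpha\max_j\|f^j\|_{I_j}.
\]
\end{Lemma}

{\bf Proof.} Let $k=\min(j,J+1-j)$. On $I_j$ we have $w_{st}\le k^{\alpha-1}w_{I_j}$. This is clear for $k=1$, and for $k\ge2$ the ratio of the two weights is at most $(2k-2)^{\alpha-1}$. Every kernel of $f^j$ has at least one variable, so $\|f^j\|_{st}\le k^{\alpha-1}\|f^j\|_{I_j}$. Now sum over $j$. \eop

\begin{Definition}[local multiplicative functionals]\label{lmf}
A local multiplicative functional is a family $Z^n_{st}\in\G_{st}\otimes T_n$ of degree at most $n$, indexed by $n\ge0$ and dyadic $s<t$, such that:
\begin{itemize}
\item $Z^0=1$ and $Z^1=\del B$;
\item $\|Z^n_{st}\|\lesssim|t-s|^{n\gamma}$ for $t-s\le1$ and every $\gamma<\alpha$;
\item $Z^n_{st}=\sum_{k=0}^nZ^k_{su}Z^{n-k}_{ut}$ for $s<u<t$;
\item the kernels are invariant under dyadic translations of all the time variables.
\end{itemize}
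It is self-similar if the substitution $B_t\to2^{-\alpha}B_{2t}$ turns $Z^n_{st}$ into $2^{-n\alpha}Z^n_{2s,2t}$. It is symmetric if $B\to-B$ multiplies $Z^n$ by $(-1)^n$.
\end{Definition}

\medskip

We now embed $B$ in a Markov process. This is only a device, since the theorems depend on the law of $B$ alone. Let
\[
\nu(d\lambda)=\frac{\alpha}{\Gamma(1-2\alpha)}\lambda^{-1-2\alpha}d\lambda\quad\text{on }(0,\infty),\qquad\text{so that}\quad 2\int(1-e^{-\lambda t})\,\nu(d\lambda)=t^{2\alpha}.
\]
Let $X_t(f)$, for $t\in\R$ and $f\in L^2(\nu;\R^d)$, be the centered Gaussian family with
\[
\E[X_s(f)X_t(g)]=\int e^{-\lambda|t-s|}f(\lambda)\cdot g(\lambda)\,\nu(d\lambda).
\]
The increments $(X_t-X_s)(f)$ extend by $L^2$-continuity to bounded $f$. Then $B_t(i):=(X_t-X_0)(e_i)$ is an fBm, and $\del B_{st}$ is measurable with respect to $(X_s,X_t)$.

Write $\X_I=\sigma(X_u;\,u\in I)$ and $\Eb_{st}=\E[\,\cdot\,|X_s,X_t]$. The covariance of $X$ is a semigroup, so $X$ is a stationary Markov process. Thus, given $X_{t_0},\ldots,X_{t_J}$ with $t_0<\cdots<t_J$, the fields $\X_{[t_j,t_{j+1}]}$ and $\X_{\R\setminus(t_0,t_J)}$ are independent. The conditional law of the piece on $[t_j,t_{j+1}]$ depends only on its two endpoints.

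\begin{Definition}[transfer norm]
For $F$ measurable with respect to $\X_{[s,t]}$ and $1\le p<\infty$, put
\[
\tn{F}_p=\sup\ \E\big[|F|^p\,\Phi\,\Psi\big]^{1/p}.
\]
The supremum is over nonnegative $\Phi\in L^2(\sigma(X_s))$ and $\Psi\in L^2(\sigma(X_t))$ of norm one.
\end{Definition}

This is a supremum of weighted $L^p$ norms. Hence it satisfies the triangle and H\"older inequalities, and
\begin{equation}\label{basic}
\tn{1}_p=1,\qquad\|F\|_{L^p}\le\tn{F}_p,\qquad\tn{\Eb_{st}F}_p\le\tn{F}_p .
\end{equation}
Its main feature is that no integrability is lost in a concatenation.

\begin{Lemma}[concatenation]\label{concat}
Let $F$ be $\X_{[s,u]}$-measurable and $G$ be $\X_{[u,t]}$-measurable. Then $\tn{FG}_p\le\tn{F}_p\tn{G}_p$, each norm being taken on the corresponding interval.
\end{Lemma}

{\bf Proof.} Put $U=\E[|F|^p\Phi\,|X_u]$ and $V=\E[|G|^p\Psi\,|X_u]$. By the Markov property, $\E[|F|^p|G|^p\Phi\Psi]=\E[UV]$. By duality, $\|U\|_{L^2}\le\tn F_p^p$ and $\|V\|_{L^2}\le\tn G_p^p$. \eop

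\begin{Lemma}[Gaussian estimates]\label{gauss}
Let $h=t-s$ and $c>0$.
\begin{enumerate}
\item $\tn{\del B_{st}}_p\lesssim h^\alpha$, and $\tn{\exp(c|\del B_{st}|)}_p\lesssim1$ if $h\le1$.
\item $\tn{\Eb_{st}f}_p\lesssim\|f\|_{st}$ for every elementary $f\in\G_{st}$.
\end{enumerate}
\end{Lemma}

{\bf Proof.} \underline{First step.} Put $\tau(\lambda)=e^{-\lambda h}$. Let $a,b\in L^2(\nu;\R^d)$ be such that
\[
|(a,b)|_*^2:=\int\frac{|a|^2+|b|^2}{1-\tau}\,d\nu<\infty .
\]
The families $X_t+X_s$ and $X_t-X_s$ are independent, with covariances $2(1+\tau)$ and $2(1-\tau)$. Therefore
\[
L=L(a,b):=(X_t+X_s)\Big(\frac{a+b}{2(1+\tau)}\Big)+(X_t-X_s)\Big(\frac{b-a}{2(1-\tau)}\Big)
\]
is well defined and $\E L^2\le|(a,b)|_*^2$. It is the unique element of the Gaussian space spanned by $X_s,X_t$ with $\E[LX_s(f)]=\langle a,f\rangle_\nu$ and $\E[LX_t(f)]=\langle b,f\rangle_\nu$ for all $f$.

Let $M=L(-a,b)$. Then $L+M$ is independent of $X_s$, and $L-M$ is independent of $X_t$. By the Cauchy--Schwarz inequality,
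\[
\E[e^L\Phi\Psi]\le\E[e^{L+M}\Phi^2]^{1/2}\,\E[e^{L-M}\Psi^2]^{1/2}=e^{(\E L^2+\E M^2)/2}.
\]
Since $|y|^p\lesssim e^y+e^{-y}$, we obtain by homogeneity
\begin{equation}\label{expL}
\tn{e^L}_1\le\exp|(a,b)|_*^2,\qquad\tn{L}_p\lesssim|(a,b)|_* .
\end{equation}
The increment $\del B_{st}(i)$ corresponds to $b=-a=(1-\tau)e_i$, for which $|(a,b)|_*^2=h^{2\alpha}$. This proves the first assertion.

\underline{Second step.} For $s<v<t$ put
\[
\xi_v(i)=L\big(-\lambda e^{-\lambda(v-s)}e_i,\ \lambda e^{-\lambda(t-v)}e_i\big).
\]
We have $(1-\tau)^{-1}\le1+(\lambda h)^{-1}$ and, for $0<r\le h$,
\[
\int\lambda^2e^{-2\lambda r}\big(1+(\lambda h)^{-1}\big)\,\nu(d\lambda)\lesssim r^{2\alpha-2}+h^{-1}r^{2\alpha-1}\lesssim r^{2\alpha-2}.
\]
So the pair defining $\xi_v(i)$ has norm $|\cdot|_*\lesssim w_{st}(v)$. Comparing covariances with $X_s$ and $X_t$ shows that $\Eb_{st}\del B_{uu'}=\int_u^{u'}\xi_v\,dv$ for $s\le u<u'\le t$.

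The conditional expectation of a Wick product is the Wick product of the conditional expectations. Hence
\[
\Eb_{st}f=\sum_m\int f_m(v)\cdot{:}\,\xi_{v_1}\otimes\cdots\otimes\xi_{v_m}{:}\ dv .
\]
Expand the Wick product into ordinary products and covariances. By (\ref{expL}) and H\"older's inequality, its transfer norm is $\lesssim\prod_jw_{st}(v_j)$. Minkowski's inequality concludes the proof. \eop

\medskip

By the second assertion, $\Eb_{st}f$ is defined by continuity for all $f\in\G_{st}$, with the same bound.

\section{Renormalization of the iterated integrals}

\subsection{From multiplicativity to dyadic sums}

Let $S^\eta$ solve (\ref{eqS}) with $C^\eta=\sum_{n=2}^NC_n^\eta$, where for now the $C_n^\eta\in T_n$ are arbitrary. We put $C^\eta_n=0$ for $n>N$. For $s,t\in\eta\Z$, the functional $S^{n,\eta}_{st}$ is elementary of degree at most $n$. The family is multiplicative and invariant under translations by $\eta\Z$. Adding $c$ to $C^\eta_n$ adds $(t-s)c$ to $S^{n,\eta}_{st}$ and leaves the lower levels unchanged.

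\begin{Lemma}[dyadic summation]\label{dyad}
Let $f_{st}\in\G_{st}$, for $s<t$ in $\eta\Z$, be invariant under translations by $\eta\Z$. Put $\Lambda_\ell=f_{0,2\ell}-f_{0\ell}-f_{\ell,2\ell}$. Then, for $\eta\le h'\le h$,
\begin{align}
\frac{\E f_{0h}}h-\frac{\E f_{0h'}}{h'}&=\sum_{h'\le\ell<h}\frac{\E\Lambda_\ell}{2\ell},\label{mean}\\
\|f_{0h}-\E f_{0h}\|&\lesssim(h/\eta)^\alpha\|f_{0\eta}-\E f_{0\eta}\|+\sum_{\eta\le\ell<h}(h/\ell)^\alpha\|\Lambda_\ell\|.\label{cent}
\end{align}
\end{Lemma}

{\bf Proof.} The first formula is a telescopic sum. By repeated bisection, $f_{0h}$ is the sum of $h/\eta$ translates of $f_{0\eta}$ and, for each $\ell$ with $\eta\le\ell<h$, of $h/(2\ell)$ translates of $\Lambda_\ell$. Subtract the expectations and apply Lemma \ref{gain} to each of these groups. \eop

\medskip

For $f=S^{n,\eta}$, multiplicativity gives
\begin{equation}\label{Lam}
\Lambda_\ell=\Lambda^{n,\eta}_\ell=\sum_{0<k<n}S^{k,\eta}_{0\ell}\,S^{n-k,\eta}_{\ell,2\ell},
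\end{equation}
which involves only lower levels.

\subsection{Renormalization conditions}

\begin{Proposition}[H\"older estimate and rate of convergence]\label{holder}
Let $n\ge1$. Assume that there are tensors $c_k$ with
\begin{equation}\label{cond}
\E S^{k,\eta}_{01}=c_k+O(\eta^\eps),\qquad2\le k\le\min(n,N).
\end{equation}
Then, for $1\le k\le n$ and $\eta\le h\le1$,
\begin{equation}\label{unif}
\|S^{k,\eta}_{0h}\|\lesssim h^{k\beta},\qquad\eta\,|C^\eta_k|\lesssim\eta^{k\beta}\quad(k\ge2).
\end{equation}
Let $\tilde S$ be built from a possibly different profile and counterterm, and satisfy {\rm(\ref{cond})} with the same $c_k$. Then, for $\eta'\le\eta\le h\le1$,
\begin{equation}\label{rate}
\|S^{k,\eta}_{0h}-\tilde S^{k,\eta'}_{0h}\|\lesssim\eta^\eps h^{k\beta-\eps}.
\end{equation}
\end{Proposition}

{\bf Proof.} We use induction on $n$. The first level is always $\del B$. Let $n\ge2$, and assume the estimates for $k<n$. By (\ref{Lam}) and Lemma \ref{prod}, for $\eta\le\ell<1$,
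\begin{equation}\label{Lb}
\|\Lambda^{n,\eta}_\ell\|\lesssim\ell^{n\beta},\qquad\|\Lambda^{n,\eta}_\ell-\tilde\Lambda^{n,\eta'}_\ell\|\lesssim\eta^\eps\ell^{n\beta-\eps}.
\end{equation}
On a single cell, $S^{n,\eta}_{0\eta}-\eta C^\eta_n$ is a fixed polynomial in $\del B_{0\eta}$ and the $\eta C^\eta_k$, $k<n$. It is homogeneous of degree $n$ if these variables are given the degrees $1$ and $k$. By scaling, a monomial of degree $j$ in $\del B_{0\eta}$ has norm $\lesssim\eta^{j\alpha}$. Hence
\begin{equation}\label{cell}
\|S^{n,\eta}_{0\eta}-\eta C^\eta_n\|\lesssim\eta^{n\beta}.
\end{equation}

\underline{First step: the centered part.} Since $n\beta>\alpha$, inequalities (\ref{cent}), (\ref{Lb}) and (\ref{cell}) give $\|S^{n,\eta}_{0h}-\E S^{n,\eta}_{0h}\|\lesssim h^{n\beta}$.

\underline{Second step: the mean.} If $n\le N$, then $n\beta<1$. We use (\ref{mean}) between $h$ and $1$, together with (\ref{cond}):
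\[
|\E S^{n,\eta}_{0h}|\lesssim h+h\sum_{h\le\ell<1}\ell^{n\beta-1}\lesssim h^{n\beta}.
\]
Taking $h=\eta$ and using (\ref{cell}) gives the bound on $C_n^\eta$.

If $n>N$, then $n\beta>1$ and $C_n^\eta=0$. We use (\ref{mean}) between $\eta$ and $h$:
\[
|\E S^{n,\eta}_{0h}|\lesssim h\,\eta^{n\beta-1}+h\sum_{\eta\le\ell<h}\ell^{n\beta-1}\lesssim h^{n\beta}.
\]

\underline{Third step: the difference.} Let $f=S^{n,\eta}-\tilde S^{n,\eta'}$ on the grid $\eta\Z$. By (\ref{unif}), $\|f_{0\eta}\|\lesssim\eta^\eps\eta^{n\beta-\eps}$. If $n\le N$, then also $|\E f_{01}|\lesssim\eta^\eps$. By (\ref{exps}), the exponent $n\beta-\eps$ exceeds $\alpha$, is less than $1$ for $n\le N$, and is greater than $1$ for $n>N$. So the first two steps apply to $f$, with this exponent and the prefactor $\eta^\eps$. \eop

\medskip

A dyadic interval $[s,t]$ is a finite union of intervals whose lengths are powers of $2$ not exceeding $1$. By Lemma \ref{prod}, $S^{n,\eta}_{st}$ therefore converges in $\G_{st}$ under (\ref{cond}). The limit is multiplicative, stationary, and depends only on the $c_k$.

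If $t-s\le1$, the lengths $h_j$ of the pieces can be taken distinct. Each term of level $n$ in the product contains at most $n$ factors of positive level. So the limit has norm $\lesssim(\sum_jh_j^\beta)^n\lesssim|t-s|^{n\beta}$.

\subsection{Choice of the counterterms}

\begin{Proposition}\label{minimal}
For every profile there are proper tensors $C^\eta_n$, vanishing for odd $n$ and satisfying {\rm(\ref{ct})}, such that {\rm(\ref{cond})} holds with tensors $c_n$ that do not depend on the profile. Moreover
\begin{equation}\label{shuffle}
\dd_iS^{n,\eta}_{st}=\del B_{st}(i)\,S^{n-1,\eta}_{st}\qquad(n\ge1).
\end{equation}
\end{Proposition}

{\bf Proof.} Applying $\dd_i$ to (\ref{eqS}) shows that $U_t=\dd_iS^\eta_{st}-(B^\eta_t(i)-B_s(i))S^\eta_{st}$ satisfies $U_s=0$ and
\[
dU_t=U_t\Big(\sum_je_j\,dB^\eta_t(j)+C^\eta dt\Big)+S^\eta_{st}\,\dd_iC^\eta\,dt .
\]
So (\ref{shuffle}) holds if $C^\eta$ is proper. If we only know that the $C^\eta_k$ with $k<n$ are proper, we get
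\begin{equation}\label{partial}
\dd_iS^{n,\eta}_{0h}=\del B_{0h}(i)\,S^{n-1,\eta}_{0h}+h\,\dd_iC^\eta_n .
\end{equation}
We shall also use the following consequence of Lemma \ref{gauss}, for elementary $f\in\G_{0h}$:
\begin{equation}\label{dual}
|\E[\del B_{0h}\,f]|=|\E[\del B_{0h}\,\Eb_{0h}f]|\lesssim h^\alpha\|f\| .
\end{equation}

Let $2\le n\le N$, and suppose the counterterms of level $k<n$ have been chosen. Since $k\alpha<1$, they are pure powers of $\eta$. So $S^{k,\eta}_{0h}$ is a rescaling of $S^{k,\eta/h}_{01}$, and rescaling multiplies the norm by $h^{k\alpha}$. Proposition \ref{holder} then gives, for {\em all} $h,\ell\ge\eta$,
\begin{equation}\label{scal}
\|S^{k,\eta}_{0h}\|\lesssim h^{k\alpha},\qquad\E\Lambda^{n,\eta}_\ell=\ell^{n\alpha}\big(b_n+O((\eta/\ell)^\eps)\big).
\end{equation}
Here $b_n=\E\sum_{0<k<n}S^k_{01}S^{n-k}_{12}$ is computed from the limits of the lower levels. It does not depend on the profile.

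\underline{Case (i): $n$ is odd.} Take $C^\eta_n=0$. Then $S^{n,\eta}$ is an odd function of $B$, so (\ref{cond}) holds with $c_n=0$.

\underline{Case (ii): $n$ is even and $n\alpha<1$.} By (\ref{mean}) and (\ref{scal}), $\E S^{n,\eta}_{0h}/h$ has a limit as $h\to\infty$. Choose $C^\eta_n$ so that this limit vanishes. By scaling, $C^\eta_n=\eta^{n\alpha-1}P_n$. Moreover
\[
\E S^{n,\eta}_{01}=-\sum_{\ell\ge1}\frac{\E\Lambda^{n,\eta}_\ell}{2\ell}=\frac{b_n}{2^{n\alpha}-2}+O(\eta^\eps),
\]
which is (\ref{cond}). Now take the expectation of (\ref{partial}), divide by $h$ and let $h\to\infty$. The left side tends to $0$. The first term on the right is $O(h^{n\alpha-1})$ by (\ref{dual}) and (\ref{scal}). Hence $\dd_iC^\eta_n=0$.

\underline{Case (iii): $n$ is even and $n\alpha=1$.} Let $\Pi$ be the orthogonal projection of $T_n$ onto the proper tensors. Choose $C^\eta_n$ proper and such that $\Pi\,\E S^{n,\eta}_{01}=0$. By (\ref{partial}),
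\[
\dd_i\E S^{n,\eta}_{01}=\E[\del B_{01}(i)S^{n-1,\eta}_{01}].
\]
By (\ref{dual}) and (\ref{rate}), this converges at rate $\eta^\eps$ to a limit independent of the profile. The linear map $(\Pi,\dd_1,\ldots,\dd_d)$ is injective on $T_n$, so (\ref{cond}) holds.

Finally, (\ref{mean}) and (\ref{scal}) give $\E S^{n,\eta}_{0\eta}/\eta=O(1+|\log\eta|)$. By scaling, $\E S^{n,\eta}_{0\eta}/\eta-C_n^\eta$ does not depend on $\eta$. This proves (\ref{ct}). \eop

\subsection{Proof of Theorem \ref{uniq}}

Given any $c_2,\ldots,c_N$, choose $C^\eta_2,\ldots,C^\eta_N$ successively so that $\E S^{n,\eta}_{01}=c_n$ exactly. Proposition \ref{holder} then applies for every $\beta$ close to $\alpha$, so the limit is a local multiplicative functional. This proves surjectivity in the second assertion.

By (\ref{rate}), the counterterms of Proposition \ref{minimal} lead to the same limit as this construction does for the corresponding $c_n$. This proves the first assertion.

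For injectivity, let $Z$ and $\tilde Z$ be local multiplicative functionals which agree below some level $n\ge2$. Then $f=Z^n-\tilde Z^n$ is additive: $f_{st}=f_{su}+f_{ut}$. Lemma \ref{gain} gives
\[
\|f_{0h}-\E f_{0h}\|\lesssim(h/\ell)^\alpha\ell^{n\beta}\longrightarrow0\qquad(\ell\to0).
\]
By stationarity it follows that $f_{st}=(t-s)\E f_{01}$. If $n\le N$, this vanishes as soon as $\E Z^n_{01}=\E\tilde Z^n_{01}$. If $n>N$, it vanishes because $\|f_{0h}\|\lesssim h^{n\beta}=o(h)$. Injectivity follows by induction on $n$.

Suppose that $1/\alpha$ is not an even integer. Then the counterterms are even and are pure powers of $\eta$, so $S$ is symmetric and self-similar. Let $Z$ have these two properties, and agree with $S$ below a level $n\le N$. If $n$ is odd, then $\E Z^n_{01}=0$. If $n$ is even, then
\[
2^{n\alpha}\,\E Z^n_{01}=\E Z^n_{02}=2\,\E Z^n_{01}+b_n ,
\]
which determines $\E Z^n_{01}$ because $n\alpha\ne1$. In both cases $Z^n=S^n$ by the previous paragraph. Hence $Z=S$. \eop

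\section{Construction of the parallel transport}

From now on $C^\eta$ is the counterterm of Proposition \ref{minimal}. We fix a connection $\A$ and an exponent $p$.

\subsection{Taylor expansion}

\begin{Lemma}[Leibniz formula]\label{leibniz}
For every tensor $P$ and every smooth matrix function $\psi$,
\[
P(\nabla)\psi=\sum_{\mu\in\mathbb N^d}\frac1{\mu!}\,\big((\dd^\mu P)(\nabla)1\big)\,\partial^\mu\psi .
\]
In particular, if $P$ is proper, then $P(\nabla)$ is the multiplication by $P[\A]=P(\nabla)1$.
\end{Lemma}

{\bf Proof.} Both sides are differential operators applied to $\psi$, so it suffices to take $\psi=e^{\zeta\cdot x}\Id$. Then $P(\nabla)\psi=e^{\zeta\cdot x}P(\nabla+\zeta)1$, and $P(e+\zeta)=\sum_\mu\zeta^\mu\,\dd^\mu P/\mu!$. \eop

\medskip

The Taylor expansion of $Y^\eta$ is the random field
\begin{equation}
\Xi^\eta_{st}(x)=\sum_{n=0}^N\big(S^{n,\eta}_{st}(\nabla)1\big)(x).
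\end{equation}
For matrix-valued random fields $F$ on $[s,u]$ and $G$ on $[u,t]$, we put
\[
(F\circ G)(x)=F(x)\,G(x+\del B_{su}).
\]
Thus $Y^\eta_{st}=Y^\eta_{su}\circ Y^\eta_{ut}$ for $s,u,t\in\eta\Z$.

\begin{Definition}[conditional seminorm]
For a random field $F$ on $[s,t]$, put
\[
[F]=\tn{\ \sup_x|\Eb_{st}F(x)|\ }_p .
\]
\end{Definition}

The fields $Y^\eta$ and $\Xi^\eta$ are continuous functions of $x$ and of finitely many increments of $B$, bounded uniformly in $x$ by integrable variables. Their conditional expectations are Gaussian integrals, and we take the versions that are continuous in $x$.

Given $X_s,X_u,X_t$, the fields $F$ and $G$ are independent and $\del B_{su}$ is known. Hence
\begin{equation}\label{markov}
\E[F\circ G\,|\,X_s,X_u,X_t]=(\Eb_{su}F)\circ(\Eb_{ut}G).
\end{equation}
By (\ref{basic}) and Lemma \ref{concat}, this gives
\begin{equation}\label{submult}
[F\circ G]\le[F]\,[G].
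\end{equation}
The coefficients of $\Xi^\eta$ are bounded functions of $x$. So Lemma \ref{gauss} and Proposition \ref{holder} give a constant $K_0$ such that, for $\eta'\le\eta\le h\le1$,
\begin{equation}\label{Xi}
[\Xi^\eta_{0h}-1]\le K_0h^\beta,\qquad[\Xi^\eta_{0h}-\tilde\Xi^{\eta'}_{0h}]\le K_0\eta^\eps .
\end{equation}
Here and below a tilde refers to a second profile, which may be equal to the first.

\subsection{Estimates for the remainders}

\begin{Lemma}[one cell]\label{onecell}
We have $[Y^\eta_{0\eta}-\Xi^\eta_{0\eta}]\lesssim\eta^\theta$.
\end{Lemma}

{\bf Proof.} Since $C^\eta$ is proper, Lemma \ref{leibniz} and (\ref{eqY}) give, for every smooth $\psi$,
\[
d\big(Y^\eta_{0u}\,\psi(x_u)\big)=Y^\eta_{0u}\Big(\sum_i(\nabla_i\psi)(x_u)\,dB^\eta_u(i)+\sum_n(C^\eta_n(\nabla)\psi)(x_u)\,du\Big).
\]
Give $dB^\eta$ the degree $1$ and $C^\eta_n\,du$ the degree $n$. Start from $\psi=1$, and iterate this identity in each term until its total degree exceeds $N$. The terms of degree at most $N$ add up to $\Xi^\eta_{0\eta}$. The remainder is a finite sum of iterated integrals, of degrees between $N+1$ and $2N$, of $Y^\eta$ times bounded functions.

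Let $z=\del B_{0\eta}$. On the cell, $B^\eta$ has total variation $\lesssim|z|$, and $\eta|C^\eta_n|\lesssim\eta^{n\beta}$. By Gronwall's lemma, $|Y^\eta_{0u}|\lesssim e^{c|z|}$. Therefore
\[
\sup_x|Y^\eta_{0\eta}(x)-\Xi^\eta_{0\eta}(x)|\lesssim e^{c|z|}\sum_{k=N+1}^{2N}(|z|+\eta^\beta)^k .
\]
We conclude by Lemma \ref{gauss} and H\"older's inequality. \eop

\begin{Lemma}[almost multiplicativity]\label{almost}
There is a constant $K$ such that, for $\eta\le h\le1/2$,
\[
[\,\Xi^\eta_{0h}\circ\Xi^\eta_{h,2h}-\Xi^\eta_{0,2h}\,]\le Kh^\theta .
\]
\end{Lemma}

{\bf Proof.} Drop the index $\eta$, and put $z=\del B_{0h}$ and $\psi_l=S^l_{h,2h}(\nabla)1$. Multiplicativity, Lemma \ref{leibniz} and (\ref{shuffle}) give
\[
\Xi_{0,2h}(x)=\sum_{k+l\le N}\big(S^k_{0h}(\nabla)\psi_l\big)(x)=\sum_{j+|\mu|+l\le N}\big(S^j_{0h}(\nabla)1\big)(x)\,\frac{z^\mu}{\mu!}\,\partial^\mu\psi_l(x).
\]
On the other hand,
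\[
(\Xi_{0h}\circ\Xi_{h,2h})(x)=\sum_{j,l\le N}\big(S^j_{0h}(\nabla)1\big)(x)\,\psi_l(x+z).
\]
By Taylor's formula, the difference is a finite sum of terms $f\,g\,\rho(x,z)$. Here $f$ is a component of some $S^j_{0h}$, $g$ is a component of some $S^l_{h,2h}$, and $\rho$ is a deterministic function with
\[
|\rho(x,z)|\lesssim|z|^k,\qquad k=\max(N+1-j-l,\,0).
\]
Conditioning on $X_0,X_h,X_{2h}$ replaces $f$ and $g$ by $\Eb_{0h}f$ and $\Eb_{h,2h}g$. By (\ref{basic}), Lemma \ref{concat} and H\"older's inequality,
\[
[f\,g\,\rho]\lesssim\tn{\Eb_{0h}f}_{2p}\ \tn{\,|z|^k}_{2p}\ \tn{\Eb_{h,2h}g}_p .
\]
By Lemma \ref{gauss} and (\ref{unif}), this is $\lesssim h^{(j+k+l)\beta}\le h^\theta$. \eop

\subsection{Uniform estimate and rate of convergence}

Fix $\gamma\in(1,\theta)$, for instance $\gamma=(1+\theta)/2$, and put $\eps_0=\eps(1-\gamma/\theta)$.

\begin{Proposition}\label{sew}
There are $L$ and $h_0>0$ such that, for $\eta\le h\le h_0$,
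\begin{equation}\label{sew1}
[Y^\eta_{0h}-\Xi^\eta_{0h}]\le Lh^\theta,\qquad[Y^\eta_{0h}]\le2^{\gamma-1}.
\end{equation}
For fixed $h\le h_0$, small $\eta$ and $\eta'\le\eta$,
\begin{equation}\label{sew2}
[Y^\eta_{0h}-\tilde Y^{\eta'}_{0h}]\lesssim\eta^{\eps_0}.
\end{equation}
\end{Proposition}

{\bf Proof.} \underline{First step.} Take $L$ larger than $K/(2^\theta-2^\gamma)$ and than the constant in Lemma \ref{onecell}. Then take $h_0\le1/2$ so small that $1+K_0h_0^\beta+Lh_0^\theta\le2^{\gamma-1}$.

The first bound in (\ref{sew1}) holds for $h=\eta$. Suppose it holds for some $h\le h_0$. By (\ref{Xi}), both $[\Xi^\eta_{0h}]$ and $[Y^\eta_{0h}]$ are then at most $2^{\gamma-1}$. Omitting $\eta$, write
\[
Y_{0,2h}-\Xi_{0,2h}=(Y_{0h}-\Xi_{0h})\circ Y_{h,2h}+\Xi_{0h}\circ(Y_{h,2h}-\Xi_{h,2h})+(\Xi_{0h}\circ\Xi_{h,2h}-\Xi_{0,2h}).
\]
By (\ref{submult}), stationarity and Lemma \ref{almost}, the seminorm of the left side is at most
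\[
2^\gamma Lh^\theta+Kh^\theta\le L(2h)^\theta .
\]
This proves (\ref{sew1}) by induction on $h$.

\underline{Second step.} Choose $L$ and $h_0$ valid for both profiles, and put $\Delta(h)=[Y^\eta_{0h}-\tilde Y^{\eta'}_{0h}]$. Both families are multiplicative. So (\ref{submult}) and (\ref{sew1}) give $\Delta(2h)\le2^\gamma\Delta(h)$. By (\ref{sew1}) and (\ref{Xi}), $\Delta(\ell)\le2L\ell^\theta+K_0\eta^\eps$. Hence
\[
\Delta(h)\le(h/\ell)^\gamma\,(2L\ell^\theta+K_0\eta^\eps),\qquad\eta\le\ell\le h .
\]
Taking $\ell$ of order $\eta^{\eps/\theta}$ gives (\ref{sew2}). \eop

\section{End of proof and final remarks}

\subsection{Proof of Theorem \ref{main}}

\underline{Convergence and universality.} Choose a partition $t_j=s+jh$, $0\le j\le J$, of $[s,t]$ which contains $\pi\cap[s,t]$ and has $h\le h_0$. Let $\X^*$ be generated by the $X_{t_j}$ and by $\X_{\R\setminus(s,t)}$. This field contains $\F^\pi_{st}$. For small $\eta$, the Markov property gives, as in (\ref{markov}),
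\begin{equation}\label{factor}
\E[Y^\eta_{st}\,|\,\X^*]=(\Eb_{t_0t_1}Y^\eta_{t_0t_1})\circ\cdots\circ(\Eb_{t_{J-1}t_J}Y^\eta_{t_{J-1}t_J}).
\end{equation}
Replace the factors one at a time by those of $\tilde Y^{\eta'}$. By Lemma \ref{concat}, (\ref{basic}) and Proposition \ref{sew},
\[
\Big\|\sup_x\big|\E[Y^\eta_{st}(x)-\tilde Y^{\eta'}_{st}(x)\,|\,\X^*]\big|\Big\|_{L^p}\lesssim J\,2^{(\gamma-1)J}\,\eta^{\eps_0}.
\]
Conditioning further on $\F^\pi_{st}$ is a contraction of $L^p$. This proves the convergence, its rate, and the independence of the profile.

\underline{Gauge covariance.} The covariant derivatives of the transformed connection are $g^{-1}\nabla_ig$, so its counterterm is $g^{-1}C^\eta[\A]g$. The solution of (\ref{eqY}) for this connection is therefore $g(x)^{-1}Y^\eta_{st}(x)g(x+\del B_{st})$. The last factor is bounded and $\F^\pi_{st}$-measurable, so the identity passes to the limit.

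\underline{Consistency.} Let $\alpha>1/4$, and use polygons. Only $C_2^\eta$ can be nonzero. Without counterterm, $\E S^{2,\eta}_{0h}=\frac12h^{2\alpha}\sum_ie_i^2=o(h)$ as $h\to\infty$. So $C^\eta_2=0$, and (\ref{eqY}) is the classical equation.

By \cite{CQ} and the continuity of rough integrals and of linear rough differential equations \cite{Lyo,FV}, $Y^\eta_{st}(x)$ converges in probability to the rough path solution. Now apply the convergence already proved to the connection $\A\otimes\Id+\Id\otimes\bar\A$, whose parallel transport is $Y^\eta\otimes\bar Y^\eta$. It shows that $Y^\eta_{st}(x)$ is bounded in $L^2$. So $Y^\eta_{st}(x)$ converges in $L^1$, and its conditional expectations converge to those of the rough path solution. \eop

\medskip

The proof also identifies the limit. The fields $\mathbf Y_{st}=\lim_{\eta\to0}\Eb_{st}Y^\eta_{st}$ satisfy, for small $h$,
\begin{equation}\label{davie}
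\mathbf Y_{st}=\Eb_{st}(\mathbf Y_{su}\circ\mathbf Y_{ut}),\qquad\Big[\mathbf Y_{s,s+h}-\sum_{n\le N}(\Eb_{s,s+h}S^n_{s,s+h})(\nabla)1\Big]\lesssim h^\theta .
\end{equation}
By the second step of the proof of Proposition \ref{sew}, no other family has these two properties. So $\mathbf Y$ solves the equation driven by the canonical functional $S$ in a conditional version of Davie's sense \cite{Dav}. It is determined by $S$ alone.

\subsection{A remark: about the first counterterm}

Take polygons, $d\ge2$ and $\alpha<1/4$. As above, $C^\eta_2=0$. By construction $C^\eta$ is invariant under $O(d)$. The invariant tensors of degree four are spanned by
\[
\sum_{i,j} e_ie_ie_je_j,\qquad\sum_{i,j} e_ie_je_ie_j,\qquad\sum_{i,j} e_ie_je_je_i .
\]
Applying $\dd_k$ shows that the proper ones are the multiples of the difference of the last two, which is $\sum_{i<j}[e_i,e_j]^2$.

Consider the linear form on $T_4$ which, by the shuffle relations, expresses the square of the L\'evy area $a$ of the first two components. It takes the value $2$ on $\sum_{i<j}[e_i,e_j]^2$. The condition in case (ii) of Proposition \ref{minimal} thus gives
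\[
C^\eta_4=-\tfrac12\,v_\alpha\,\eta^{4\alpha-1}\sum_{i<j}[e_i,e_j]^2,\qquad v_\alpha=\lim_{h\to\infty}h^{-1}\,\E(a^1_{0h})^2 .
\]
We have $v_\alpha>0$. Otherwise $\E(a^\eta_{01})^2$ would converge by Theorem \ref{uniq}, whereas it diverges \cite{CQ}.

This formula shows why equations that are nonlinear in the unknown are left out. If the $\nabla_i$ are replaced by general vector fields $V_i$, the counterterm becomes $-\frac12v_\alpha\eta^{4\alpha-1}\sum_{i<j}[V_i,V_j]^2$. This is a backward diffusion operator, and it is not the drift of any ordinary equation. With the opposite sign, it is the kind of generator that appears in Hairer's limit \cite{Hai}. We make no claim in that case. Nor do we treat approximations by convolution, such as those of \cite{Unt}, which are not local at the scale of the mesh.

\subsection{A remark: about the probabilistic meaning of the limit}

We close with two consequences in which no generalized object appears.

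\medskip

{\em Compact groups.} Let the $\A_i$ be constant, and let them represent an orthonormal basis, for an invariant scalar product, of the Lie algebra of a compact group in an irreducible representation. For polygons, $C^\eta$ is $O(d)$-invariant. So $C^\eta[\A]$ commutes with the representation, and by Schur's lemma it is a scalar $c^\eta$. The solution $U^\eta$ of the {\em unrenormalized} equation $dU=U\sum_i\A_i\,dB^\eta(i)$ therefore satisfies, in every $L^p$,
\[
\E[U^\eta_{st}\,|\,\F^\pi_{st}]=e^{-(t-s)c^\eta}\big(Y^\pi_{st}+O(\eta^{\eps_0})\big).
\]
By (\ref{davie}), $Y^\pi_{st}$ does not vanish identically when $t-s$ is a small power of $2$. Theorem \ref{main} then gives the exact asymptotics of the conditional means of the classical Wong--Zakai scheme.

\medskip

{\em Tilted measures.} Let $\A$ be a real scalar one-form. Then $Y^\eta_{st}(x)$ is the exponential of the line integral of $\A$ plus the counterterm. After normalization it is the density of a probability measure $\mathbb Q^\eta$. We claim that on each $\F^\pi_{st}$ the measures $\mathbb Q^\eta$ converge in total variation to a probability measure equivalent to that of fBm.

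Since the unnormalized densities converge in $L^1$, it suffices to show that $Y^\pi_{st}(x)>0$ almost surely. Choose $p$ with $p\beta>1$. By (\ref{Xi}) and (\ref{sew1}), the event $\inf_x\mathbf Y_{0h}(x)\le1/2$ has probability $O(h^{p\beta})$. So the limit of the product (\ref{factor}) is nonnegative, and it is positive outside an event of probability $O(h^{p\beta-1})$. Its conditional expectation is $Y^\pi_{st}(x)$, so it vanishes almost surely on $\{Y^\pi_{st}(x)=0\}$. Letting $h\to0$ proves the claim.

Thus, for every Hurst index, the exponential of a line integral along fBm defines a canonical law for the path at dyadic times, even though for $\alpha\le1/4$ the line integral itself need not exist as a random variable.

\end{document}
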